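# Doubly exponential bounds for Fano varieties and pluricanonical maps

Claude

*Autonomous unpublished manuscript*

**Abstract.** Fano threefolds with canonical Gorenstein singularities have degree at most 72. We show that in dimension $n$ the degree is at most $2^{C2^n}$, which is optimal up to the absolute constant $C$. We also prove effective, doubly exponential versions of Birkar's boundedness theorem for $\varepsilon$-lc Fano varieties and of the Hacon–McKernan–Takayama–Tsuji theorem. In particular, $|kK_V|$ is birational for every smooth projective $n$-fold $V$ of general type and every $k\ge 2^{Cn2^n}$.

## 1. Introduction

We work over $\mathbb C$. Let $0<\varepsilon\le1$ and put
$$B=B(n,\varepsilon)=(2/\varepsilon)^{Cn2^n}.$$
The following statements hold for an absolute, effectively computable constant $C$.

**Theorem A.** *Let $X$ be an $\varepsilon$-lc Fano variety of dimension $n$.*

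1. *We have $(-K_X)^n\le B$ and $\alpha(X)\ge 1/B$. The Cartier index of $K_X$ at each point is at most $B^n$.*
2. *If $rK_X$ is Cartier, then $(-K_X)^n\le(2r)^{C2^n}$.*

**Theorem B.** *Let $X$ be a projective $\varepsilon$-lc variety of dimension $n$. Let $L$ be an ample $\mathbb Q$-Cartier Weil divisor with $K_X\sim_{\mathbb Q}\kappa L$, where $\kappa\in\{-1,0,1\}$. Then $L^n\ge B^{-n}$, and $|K_X+kL|$ is birational for every integer $k\ge B$.*

Applying Theorem B to the canonical model [BCHM], and enlarging $C$, gives:

**Corollary C.** *If $V$ is a smooth projective $n$-fold of general type, then $|kK_V|$ is birational for all $k\ge2^{Cn2^n}$, and $\operatorname{vol}(K_V)\ge2^{-Cn^22^n}$.*

### Previous results

*Fano varieties.* Prokhorov [P] proved the sharp degree bound 72 for canonical Gorenstein Fano threefolds, and Karzhemanov [K] completed the classification in degree greater than 64. Jiang–Zhang–Zou [JZZ] extended the bound 72 to all canonical Fano threefolds.

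For canonical fourfolds, Birkar [B3] gave an explicit bound. Bie–Yu [BY] obtained the sharp bound 3528 in the $\mathbb Q$-factorial Gorenstein case of Picard number one.

In arbitrary dimension, boundedness is due to Hacon–McKernan–Xu [HMX] for fixed index and to Birkar [B1] for fixed $\varepsilon$. Bie–Du–Yu [BDY], building on work of Jiao, proved $(-K_X)^n\le C_n\varepsilon^{-(2^n-n-1)}$. Their exponent of $\varepsilon$ is optimal and is better than ours. Their constant $C_n$, however, comes from Birkar's theorem and is not explicit. To our knowledge no explicit bound was known for $n\ge5$, even for canonical Gorenstein singularities.

*Birationality.* Hacon–McKernan, Takayama and Tsuji [HM, Ta, Ts] proved that there is a least $r_n$ such that $|kK_V|$ is birational for all $k\ge r_n$ and all smooth $n$-folds $V$ of general type. Without explicit constants, Theorem B is contained in [B2]. Bombieri proved $r_2=5$, and explicit bounds for $r_3$ are due to Chen–Chen [CC]. To our knowledge no explicit bound for $r_n$ was known for any $n\ge4$.

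### Sharpness

Let $s_1=2,\ s_2=3,\ s_3=7,\dots$ be Sylvester's sequence. The Fano variety
$$\mathbb P\big(1,1,2(s_n-1)/s_{n-1},\dots,2(s_n-1)/s_1\big)$$
is canonical and Gorenstein, of degree $2(s_n-1)^2\ge2^{2^{n-1}}$ (see [BKN]). For $n=3$ it is $\mathbb P(1,1,4,6)$. So by Theorem A(2), the largest degree $M_n$ of a canonical Gorenstein Fano $n$-fold satisfies
$$\log_2\log_2M_n=n+O(1).$$
We do not determine $M_n$ exactly, and we do not optimize $C$.

For large $n$, Esser–Totaro–Wang [ETW] constructed smooth $n$-folds of general type with volume less than $2^{-2^{n/2}}$. They stated the expectation that the optimal bounds are doubly exponential. Corollary C confirms this.

### Method

The main new ingredient is Theorem 3.1, a lower bound for the $\alpha$-invariant that is linear in the inverse of a volume. In the toric case such bounds come from Diophantine approximation, as in the work of Hensley, Lagarias–Ziegler and Borisov–Borisov. Birkar reduces to toric geometry by means of complements. We instead count sections to find functions of small degree in which a nearly extremal valuation is monomial. We then apply Minkowski's theorem on the resulting branched cover of a torus.

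Section 4 passes from a variety to a covering family of subvarieties. It combines the differentiation argument of Faltings and Ein–Küchle–Lazarsfeld [EKL] with the usual lifting of sections from non-klt centres. It is guided by the successive minima of [AI, FL].

## 2. Preliminaries

Fix $\varepsilon$. The symbol $\gamma_t$, or $\gamma$ when the dimension $t$ is understood, denotes a quantity $(2/\varepsilon)^{p(t)}$, where $p$ is a polynomial with nonnegative, absolute, computable coefficients. It may change from line to line. For example, $t!\,\gamma_t^{\,t}$ is bounded by another such quantity. All $O$-constants are absolute and computable.

Pullbacks of $\mathbb Q$-Cartier divisors are denoted by the same letter, and $H^0(N)$ is a space of rational functions. In a pair $(X,\Delta)$, **the divisor $\Delta$ may have negative coefficients**. We write $\Delta_Y$ for its crepant pullback to $Y$, and $A$ for the log discrepancy. The pair is $\varepsilon$-lc if $A(\operatorname{ord}_E)\ge\varepsilon$ for all prime divisors $E$ on or over $X$, and klt if these numbers are positive. Put
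$$\alpha(X,\Delta;L)=\inf\{A(\operatorname{ord}_E)/\operatorname{ord}_E(D)\ :\ E\text{ over }X,\ 0\le D\sim_{\mathbb Q}L\},$$
and $\alpha(X)=\alpha(X,0;-K_X)$.

The *boundary* of a log resolution is a simple normal crossing (snc) divisor containing the exceptional locus and all divisors under discussion. For a rational top form $\eta$, put $a_E(\eta)=\operatorname{ord}_E\eta+1$. Both $a$ and $A$ extend linearly to monomial valuations $v$ on log resolutions, and
$$A(v)=a_v(\eta)-v(\operatorname{div}_X\eta+\Delta).\tag{2.1}$$

**Lemma 2.1.** *Let $M$ be an ample $\mathbb Q$-divisor on a smooth projective variety $Y$, with fractional part supported on an snc boundary. Let $E_1,\dots,E_c$ be boundary components along which $M$ is integral, and let $G$ be a component of $\bigcap E_i$. Then every section of $(K_Y+\sum E_i+\lceil M\rceil)|_G$ extends to $Y$.*

*Proof.* For small $\delta>0$, the divisor $M+\delta\sum_{i\ge2}E_i$ is ample with round-up $\lceil M\rceil+\sum_{i\ge2}E_i$. By Kawamata–Viehweg vanishing, restriction to $E_1$ is surjective. Repeat on $E_1$. ∎

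Let $X$ be normal and projective of dimension $t$, and let $L$ be an ample $\mathbb Q$-divisor. A *flag valuation of rank $c$* is a surjective valuation $\nu:\mathbb C(X)^*\to\mathbb Z^c$ whose centre on some model has codimension $c$. Here $\mathbb Z^c$ is ordered lexicographically in some basis.

On any sufficiently high log resolution, the centre of $\nu$ is a component $G$ of an intersection $E_1\cap\dots\cap E_c$ of boundary divisors, and the values of their local equations form a basis of $\mathbb Z^c$. To see this, resolve functions whose values form a basis.

Let $P_\nu(L)$ be the closure of $\{\nu(D):0\le D\sim_{\mathbb Q}L\}$. For $c=t$ this is the Okounkov body, a convex body of volume $L^t/t!$ [LM].

**Lemma 2.2.** *Let $u$ be a rational interior point of $P_\nu(L)$. On a suitable log resolution there is an effective $\mathbb Q$-divisor $D$, supported on the boundary and containing $E_1,\dots,E_c$, such that $\nu(D)=u$ and $L-D$ is ample. One resolution can serve for finitely many $u$ and can resolve any other given data.*

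*Proof.* Choose effective $D_j\sim_{\mathbb Q}L$ with $u$ interior to the convex hull of the $\nu(D_j)$. Resolve by blow-ups. The boundary then supports an effective $R$ containing all $E_i$, with $L-R$ ample. Take $D=\delta R+(1-\delta)\sum\theta_jD_j$, with $\delta$ small and a suitable rational convex combination. ∎

Define
$$\mu(L)=\inf\{s>0: sP_\nu(L)+\mathbb Z^t=\mathbb R^t\text{ for some flag valuation }\nu\text{ of rank }t\}.$$
For a $\mathbb Q$-Cartier $\mathbb Q$-divisor $M$, let $\Omega(M)$ be the vector space of rational $t$-forms $\eta$ with $a_E(\eta)+\operatorname{ord}_EM>0$ for all $E$. It embeds in $H^0(K_X+\lceil M\rceil)$.

**Lemma 2.3.** *Let $m>\mu(L)$, $k\ge3m$ and $M\sim_{\mathbb Q}kL$. Then $m^tL^t\ge1$ and*
$$\dim\Omega(M)\ge(k-m)^tL^t/t!.$$
*The ratios of elements of $\Omega(M)$ generate a field of transcendence degree $t$.*

*Proof.* Choose $P=P_\nu(L)$ with $\operatorname{int}(mP)+\mathbb Z^t=\mathbb R^t$. Then $\operatorname{vol}(mP)\ge1$. Put $S=(\nu(M)+\mathbb Z^t)\cap\operatorname{int}(kP)$.

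Average over the sets $x+(k-m)P$, with $x$ in a fundamental domain contained in $\operatorname{int}(mP)$. This gives $\#S\ge(k-m)^t\operatorname{vol}P$.

Each set $(k-m)x+\operatorname{int}(mP)$ with $x\in P$ meets $S$. Taking $x$ to minimize and then to maximize a linear form shows that $S$ lies in no hyperplane.

For $u\in S$, take $D$ from Lemma 2.2 applied to $kL$. Then $M-D$ is ample and is integral along the $E_i$. Lemma 2.1 gives a section $\eta_u$ of $K_Y+\sum E_i+\lceil M-D\rceil$ that does not vanish at the point $G$. Since $\sum E_i+\lceil M-D\rceil\le\lceil M\rceil$, we have $\eta_u\in\Omega(M)$. Finally $\nu(\eta_u/\eta_{u'})=u-u'$, which gives both assertions about $\Omega(M)$. ∎

Our induction takes place in the following class.

**Definition 2.4.** Fix $\kappa\in\{-1,0,1\}$. A triple $(X,\Delta,L)$ is *$\lambda$-admissible* if:

- $(X,\Delta)$ is projective and $\varepsilon$-lc, $L$ is an ample $\mathbb Q$-divisor, and $K_X+\Delta\sim_{\mathbb Q}\kappa L$;
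- $\Delta$ and the fractional part of $L$ are supported on a reduced divisor $\Sigma$;
- there is an effective $\Xi\sim_{\mathbb Q}\lambda L$ with $\Delta+\Xi\ge\Sigma$.

Note that if $\Sigma\ne0$, then $\alpha(X,\Delta;L)\le\lambda$.

## 3. A linear bound for thresholds

**Theorem 3.1.** *Let $(X,\Delta,L)$ be $\lambda$-admissible of dimension $t\ge1$. Let $m$ be an integer with $m>\mu(L)$ and $m\ge\lambda$. Then*
$$\alpha(X,\Delta;L)+1+\kappa\ \ge\ \frac{m}{\gamma_t\,(mL)^t}.$$

### 3.1. Reduction to $\kappa=-1$

Suppose $\kappa\ge0$. Choose $0\ne\eta\in\Omega(4mL-\Xi)$ and put
$$R=\operatorname{div}\eta+\Delta+4mL\sim_{\mathbb Q}(4m+\kappa)L.$$
The coefficients of $R$ are positive along $\Sigma$ and are nonnegative integers elsewhere. Put $\Delta'=\Delta-\frac{1+\kappa}{4m+\kappa}R$, so that $K_X+\Delta'\sim_{\mathbb Q}-L$.

The divisors $\operatorname{Supp}R$ and $\Xi+2R$ make $(X,\Delta',L)$ admissible with parameter at most $11m$. Moreover $\alpha(X,\Delta';L)\le\alpha(X,\Delta;L)+1+\kappa$. So it suffices to treat $\kappa=-1$, and we may then take $L=-(K_X+\Delta)$.

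### 3.2. Degrees

Put $H=mL$, $d=H^t\ge1$ and $\deg N=N\cdot H^{t-1}/d$. Let $\Delta^-$ be the negative part of $\Delta$. Since $\Sigma-\Delta\le\Xi$,
$$\deg\Sigma\le1/\varepsilon,\qquad\deg\lceil\Delta^-\rceil\le1,\qquad\deg K_X\le1.$$

If $N\ge0$ and $H^0(N)$ contains a transcendence basis $y=(y_1,\dots,y_t)$, then
$$h^0(N)-t\le(\deg N)^td,\qquad[\mathbb C(X):\mathbb C(y)]\le(\deg N)^td.\tag{3.1}$$
Indeed, both left sides are at most $M^t$, where $M$ is the free moving part of $|N|$ on a resolution. The Khovanskii–Teissier inequality gives $M^td^{t-1}\le(M\cdot H^{t-1})^t$.

Write $\omega_y=\bigwedge dy_i/y_i$. Its poles are simple and lie on the divisors of the $y_i$.

By Lemma 2.3 there is an effective $N_0\sim K_X+\lceil3H\rceil$ such that $H^0(N_0)$ contains a transcendence basis. Let $\omega$ be the corresponding logarithmic form. From now on take $K_X=\operatorname{div}\omega$; this changes $H$ by an integral principal divisor. The negative part of $K_X$ has degree at most $\gamma$, and hence so does the positive part. Put
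$$N=N_0+K_X^++K_X^-+\lceil\Delta^-\rceil,\qquad V_j=H^0(jN).$$
The divisor $K_X+\lceil3jH\rceil$ is linearly equivalent to a divisor that is at most $jN$. Thus
$$\deg N\le\gamma,\qquad K_X\le N,\qquad L\le N,\qquad\dim V_j\ge j^td/t!.\tag{3.2}$$

Fix $v=\operatorname{ord}_E$, and put
$$T=\sup\{v(D):0\le D\sim_{\mathbb Q}H\},\qquad\beta=3A(v)/T.$$
We must prove $\beta\ge1/(\gamma d)$. We may assume $A(v)\le T$.

### 3.3. A function of large order

**Lemma 3.2.** *There are $j\le\gamma$ and $0\ne g\in V_j$ with $|v(g)|\ge T/2$. In particular $A(v)<\beta|v(g)|$.*

*Proof.* For $0\le x\le T$ we have
$$\operatorname{vol}(H-xE)\le(1-(x/T)^t)\,d.$$
To see this, take an Okounkov body with first coordinate $v$. The left side is $t!$ times the volume of its part where $v\ge x$ [LM]. Now shrink the body by the factor $x/T$ towards a point with $v=0$.

Let $j>6$ be divisible by 3. Suppose that $|v(\eta/\eta')|<T$ for all nonzero $\eta,\eta'\in\Omega(jH)$.

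Choose an effective $D\sim_{\mathbb Q}H$ with $(j-3)v(D)\ge(j-4)T$. The subspace $\Omega(jH-(j-3)D)$ is nonzero by Lemma 2.3. Comparing with one of its elements shows that $a_v(\eta)+v(jH)>(j-5)T$ for every nonzero $\eta\in\Omega(jH)$.

The divisors $\operatorname{div}\eta+\Delta+\Xi+jH$ are effective, of class $(jm-1+\lambda)L$, and $jm-1+\lambda\le(j+1)m$. By (2.1) they have order greater than $(j-6)T$ along $E$. They form a generically finite linear system, so
$$\frac{(j-1)^td}{t!}-t\le\operatorname{vol}\big((j+1)H-(j-6)TE\big)\le\big((j+1)^t-(j-6)^t\big)d.$$
This fails for some $j\le\gamma$. For that $j$, some ratio $\eta/\eta'$ satisfies $|v(\eta/\eta')|\ge T$. It is a ratio of two elements of $V_j$, and one of them is the required $g$. ∎

### 3.4. Raising the rank

For $\xi\in\mathbb Q^r$ we use formal monomials $y^\xi$, with $\operatorname{div}y^\xi=\sum\xi_i\operatorname{div}y_i$.

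**Lemma 3.3.** *Let $r<t$ and $y_1=g,y_2,\dots,y_r\in V_j$. Suppose that a monomial valuation $w$ on a log resolution has $\mathbb Q$-independent values $w(y_i)$ and satisfies $A(w)<\beta|w(g)|$. Then there are $J\le\gamma j$, a function $y_{r+1}\in V_J$, and a monomial valuation with the same two properties for $y_1,\dots,y_{r+1}$.*

*Proof.* **Choice of $w$.** Take a log resolution $Y$ of $\Delta$, $\omega$ and the $y_i$ on which $w$ is monomial. Slightly increase the coefficients of $\Delta_Y$ along the boundary, by general rational amounts, to obtain a klt $\Delta'$ with $-(K_Y+\Delta')$ ample. Let $A'$ be its log discrepancy.

Replace $w$ by a minimizer of $A'$ among monomial valuations on $Y$ with the same values on all $y_i$. If the perturbation is small, the inequality $A(w)<\beta|w(g)|$ persists.

This minimization is a linear program on each cone of the dual complex, so we may take $w$ to be a vertex. Since the $w(y_i)$ are independent, $w$ then has positive weights on exactly $r$ components $E_1,\dots,E_r$, and the matrix $(\operatorname{ord}_{E_i}y_k)$ is invertible. Let $G$ be the centre of $w$.

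Choose $\xi\in\mathbb Q^r$ so that $\Theta=\Delta'+\operatorname{div}y^\xi$ has coefficient 1 along each $E_i$. By minimality of $w$, every other component meeting $G$ has coefficient at most 1 in $\Theta$. Equality is excluded because $\Delta'$ is general. So the pair induced on $G$ by adjunction is klt.

On any higher log resolution $Y'$, the centre $G'$ of $w$ is birational to $G$ and lies on exactly $r$ boundary components $E'_i$. These have coefficient 1 in $\Theta_{Y'}$. All other components meeting $G'$ have coefficient less than 1.

Let $J$ be a multiple of $j$. Since $w$ has rational rank $r$, for each nonzero $f\in V_J$ there is a function $f^ky^u$ of value zero, with $k>0$ and $u\in\mathbb Z^r$.

**Case 1: some such function has nonconstant residue.** Take $Y'$ resolving $f$ as well. Some component $E'$ of $\operatorname{div}(f^ky^u)$ meets $G'$, and it is not among the $E_i'$. The matrix of orders of $y_1,\dots,y_r,f$ along $E'_1,\dots,E'_r,E'$ is then invertible. Give $E'$ a small general weight and take $y_{r+1}=f$.

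**Case 2: all these residues are constant.** We show that $J/j\le\gamma$. Taking $J/j$ larger then forces Case 1.

In this case, every monomial of value zero in elements of $V_J$ has constant residue. In particular, $w$ takes exactly $\dim V_J$ values on $V_J\setminus0$.

Choose $f_1,\dots,f_r\in V_J$ whose values have the largest absolute determinant in the value group. In the basis $w(f_i)$, all values of $V_J\setminus 0$ lie in $[-1,1]^r$. Divide this cube into cubes of side $j/J$. One of them contains the distinct values of functions $\varphi_1,\dots,\varphi_q\in V_J$, where
$$q\ge(j/2J)^r\dim V_J.\tag{3.3}$$
Thus $w(\varphi_k)=w(\psi_k)$ for monomials
$$\psi_k=y^\zeta\prod_if_i^{\theta_{ki}},\qquad0\le\theta_{ki}\le j/J,$$
with rational exponents and with $\zeta$ independent of $k$.

Take $Y'$ resolving all these functions. A power of $\varphi_k/\psi_k$ restricts to a nonzero constant on $G'$. Hence no component of $\operatorname{div}(\varphi_k/\psi_k)$ meets $G'$.

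Add to $\Theta_{Y'}$ a small effective divisor in the boundary, so that the negative of the log canonical divisor becomes ample. Then add $\operatorname{div}y^{\xi'}$, with $\xi'$ small, to restore the coefficient 1 along the $E'_i$. Call the result $\Theta'$. Its other components meeting $G'$ still have coefficient less than 1.

The divisor
$$M_k=-(\operatorname{div}_{Y'}\omega+\Theta')-\operatorname{div}\psi_k$$
is ample and is integral along the $E'_i$. In a neighbourhood of $G'$, the form $\varphi_k\omega$ is a section of $K_{Y'}+\sum E'_i+\lceil M_k\rceil$, and its restriction to $G'$ is nonzero. By Lemma 2.1, that restriction extends to a global section $\eta_k$. We have $w(\eta_k/\omega)=w(\varphi_k)$, so the $\eta_k$ are linearly independent.

On $X$ we have $M_k\le L-\operatorname{div}y^{\xi+\xi'+\zeta}+rjN$. Multiply all the $\eta_k/\omega$ by the single function $y^{-\lfloor\xi+\xi'+\zeta\rfloor}$. By (3.2) the products lie in $H^0(N')$, where $N'$ is $(2+2rj)N$ plus the pushforward of $\sum E'_i$.

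Each $E_i'$ is a component of some $\operatorname{div}y_k$, so $\deg N'\le\gamma j$. Hence $q\le\gamma j^td$ by (3.1). Together with (3.2) and (3.3), this gives $(J/j)^{t-r}\le\gamma$. ∎

### 3.5. Moving a valuation on a cover of a torus

Let $y$ be a transcendence basis of $\mathbb C(X)$, and let $\pi:U\to\mathbb T=\mathbb G_m^t$ be the normalization in $\mathbb C(X)$. Let $R$ be its ramification divisor, and let $\Phi$ be a Laurent polynomial defining $\pi_*R$.

Let $w$ be a real valuation such that $a=w(y)\in\mathbb R^t$ has $\mathbb Q$-independent coordinates. Let $e$ be its ramification index over $\mathbb C(y)$. In the basis $w(y_i)$, the value group of $w$ is dual to a lattice $\Lambda\subset\mathbb Z^t$ of index $e$.

**Lemma 3.4.** *Let $b\in\Lambda$. Suppose the linear form $b-a$ varies by less than $e/2$ on the Newton polytope of $\Phi$. Then there are valuations $w_c$ for $c\in[a,b]$, with $w_a=w$, such that:*

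1. *$w_c$ extends the monomial valuation of $\mathbb C(y)$ with weight $c$;*
2. *for each $f\neq0$, the function $c\mapsto w_c(f)$ is continuous and piecewise linear;*
3. *$w_c$ has ramification index $e$ whenever $c$ has independent coordinates;*
4. *$w_b$ is integer valued.*

*Proof.* Take a smooth projective fan refining the normal fan of the Newton polytope. In its toric variety, the closure $Z$ of $\pi_*R$ contains no fixed point. Extend $\pi$ to the normalization of this toric variety in $\mathbb C(X)$.

Let $p$ lie over the fixed point of a maximal cone $\sigma$. By purity, $\pi$ is unramified over $\mathbb T$ near $p$. It is therefore analytically the toric morphism given by a sublattice $\Lambda_p\subset\mathbb Z^t$. Expansion in $\mathbb C[[\sigma^\vee\cap\Lambda_p^*]]$ defines monomial valuations $w_{p,c}$ for $c\in\sigma$.

Take $\sigma$ containing $a$. The indices of the $\Lambda_p$ sum to $\deg\pi$, so the $w_{p,a}$ are all the extensions of the monomial valuation of weight $a$. Thus $w=w_{p,a}$ and $\Lambda=\Lambda_p$ for some $p$.

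Since $a$ lies in no rational hyperplane, the open segment $(a,b)$ meets no cone of codimension two or more. It suffices to continue the family across each wall that it meets, without changing the lattice.

Consider such a wall, reached in the chart at a point $p$ with $\Lambda_p=\Lambda$. Let $\chi\in\mathbb Z^t$ be its primitive normal, and write $\langle\chi,\Lambda\rangle=k\mathbb Z$ with $k>0$. Let $C_0$ be the corresponding invariant curve, and let $C$ be the curve over $C_0$ through $p$. At a general point of $C$, the local degree of $\pi$ is $e/k$.

Put $\ell=Z\cdot C_0$. The Newton polytope contains a translate of the segment $[0,\ell\chi]$. The points $a$ and $b$ lie strictly on opposite sides of the wall, so $|\langle\chi,b-a\rangle|>k$. The hypothesis therefore gives
$$\ell<e/(2k).\tag{3.4}$$

*We claim that $C$ is disjoint from the closure of $R$.* Suppose they meet at $q$. The local degree $n_q$ of $\pi$ at $q$ is at least $e/k$.

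Take a small polydisc $\mathbb D^{t-1}\times\mathbb D$ at $\pi(q)$, in which $C_0=\{0\}\times\mathbb D$ and $Z$ is finite over $\mathbb D^{t-1}$. Take the component of its preimage containing $q$. Over a general disc $\{x\}\times\mathbb D$, this is a smooth cover of degree $n_q$. Its total ramification is positive and at most $\ell$.

The total space is irreducible, so monodromy in $x$ permutes the connected components of this cover transitively. They therefore have a common degree $n'$, and $n'\ge2$ because one of them is ramified. Each has total ramification at least $n'-1\ge n'/2$. Hence $\ell\ge n_q/2$, contradicting (3.4). This proves the claim.

It follows that $\pi$ is locally toric along $C$, and that $C$ is a connected component of $\pi^{-1}(C_0)$. Using the moment map, choose a small neighbourhood of $C_0$ whose intersection with $\mathbb T$ is homotopy equivalent to $\mathbb T$. The component of its preimage containing $C$ is unramified over $\mathbb T$. So it is the toric cover given by a single sublattice, which must be $\Lambda$. The monomial valuations of this toric cover continue the family across the wall. ∎

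### 3.6. Proof of Theorem 3.1

By Lemmas 3.2 and 3.3, there are $j\le\gamma$ and a monomial valuation $w$ with $A(w)<\beta|w(g)|$, such that $V_j$ contains $g$ and contains $t$ functions with independent values. The residue field of $w$ is $\mathbb C$.

Choose new $y_1,\dots,y_t\in V_j$ whose values have the largest absolute determinant $e$ in the value group. Use the notation of §3.5, and let $\|\cdot\|$ be the sup norm. In the basis $w(y_i)$, all values of $V_j\setminus0$ lie in $[-1,1]^t$. Hence $\dim V_j\le3^te$ and $|w(g)|\le t\|a\|$. With (3.1) and (3.2), we get
$$d/\gamma\le e\le\gamma d,\qquad A(w)\le t\beta\|a\|.\tag{3.5}$$

*The degree of $\Phi$.* Let $H'$ be the pullback of a hyperplane under $(1:y):Y\to\mathbb P^t$, where $Y$ is a resolution. Let $\Gamma$ be the preimage of a general line. By Riemann–Hurwitz and Riemann–Roch, the total ramification of $\Gamma$ over the line is $2h^0(K_\Gamma+H')$.

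Kawamata–Viehweg vanishing shows that $H^0(K_Y+tH')\to H^0(K_\Gamma+H')$ is surjective. So we may take $\Phi$ to be a polynomial with
$$\deg\Phi\le2h^0((tj+1)N)\le\gamma d\le\gamma e.$$

*Minkowski's theorem.* Let $0<\rho<1$. The symmetric convex body
$$\{sa/\|a\|+u:\ |s|\le e\rho^{1-t},\ \|u\|\le\rho\}$$
has volume greater than $2^te$. It therefore contains a nonzero $b=sa/\|a\|+u\in\Lambda$. As $\rho<1$, we have $s\ne0$, and we may take $s>0$.

Rescale $w$ by $s/\|a\|$. Then $\|b-a\|\le\rho$ and $A(w)\le t\beta e\rho^{1-t}$. If $\rho\le1/\gamma$, then Lemma 3.4 applies and gives valuations $w_c$.

*The change in log discrepancy.* The divisor $L_y=-(\operatorname{div}_X\omega_y+\Delta)$ is ample. Choose $N'$ with $N'\ge jN$, $N'\ge L_y$ and $\deg N'\le\gamma$. If $kL_y$ is very ample, then
$$w_c(L_y)=-\tfrac1k\min_fw_c(f),$$
where $f$ runs over a basis of $H^0(kL_y)$.

At a point $c$ with independent coordinates, write $w_c(f)=\langle\xi,c\rangle$ with $\xi\in\mathbb Q^t$. The same formula holds near $c$. Suppose $\xi_i\ne0$, and replace $y_i^k$ by $f$ in the list $y_1^k,\dots,y_t^k\in H^0(kN')$. The values of the new list generate a subgroup of index $k^{t-1}|\xi_i|e$ in the value group.

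This index is at most the degree of the corresponding field extension, which is at most $\gamma k^td$ by (3.1). So $\|\xi\|\le\gamma k$ by (3.5). Consequently
$$|w_b(L_y)-w(L_y)|\le\gamma\rho.$$

The valuation $w_b$ is a positive integer multiple of some $\operatorname{ord}_{E'}$, where $E'$ lies over a toric divisor. Thus $A(w_b)\ge\varepsilon$ and $a_{w_b}(\omega_y)=0$. Also $a_w(\omega_y)=0$, because the $w(y_i)$ are independent. By (2.1),
$$\varepsilon\le A(w_b)\le A(w)+\gamma\rho\le t\beta e\rho^{1-t}+\gamma\rho.$$
Choose $\rho$ of the form $1/\gamma$, small enough that the last term is at most $\varepsilon/2$. Since $e\le\gamma d$, we obtain $\beta\ge1/(\gamma d)$. ∎

## 4. Descent to a covering family

Let $\tau(L)$ be the supremum of $\operatorname{mult}_xD$ over effective $D\sim_{\mathbb Q}L$, where $x$ is very general. Counting sections gives $L^t\le\tau(L)^t$. For a point we set $L^0=1$, $\mu=0$ and $\alpha=\infty$.

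**Proposition 4.1.** *Let $(X,\Delta,L)$ be $\lambda$-admissible of dimension $t\ge1$, and put $\tau=\tau(L)$.*

(a) *A subvariety $F$ of codimension $c$ through a very general point satisfies $L^t\le t!\,\tau^c(L^{t-c}\cdot F)$.*

(b) *There is a covering family of proper subvarieties such that the normalization $F$ of a very general member carries a $\lambda'$-admissible triple $(F,\Delta_F,L_F)$. Here $L_F=L|_F$, the constants $\varepsilon$ and $\kappa$ are unchanged, and*
$$0<\lambda'\le\lambda+\gamma_t/\tau,\qquad\mu(L)\le\mu(L_F)+\gamma_t/\tau.$$

(c) *If $\kappa=-1$ and $\lambda'<1$, then $\dim F>0$ and $\alpha(F,\Delta_F;L_F)\le\lambda'$.*

*Proof.* **Step 1: the transverse body.** Consider any covering family of subvarieties of codimension $c$. After cutting down its base and resolving, we have a fibration $Y\to Z$ of smooth projective varieties, with $\dim Z=c$, and a generically finite morphism $g:Y\to X$. A very general fibre $\tilde F$ is a resolution of the normalization $F$ of a member.

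Let $z_1,\dots,z_c$ be local coordinates on $Z$ vanishing on $\tilde F$. For a function expanded in $z$, let $\nu$ be the least exponent that occurs, ordering by total degree and then lexicographically. We call the corresponding coefficient, a function on $\tilde F$, the *leading coefficient*.

At the generic point of $\tilde F$, the map $g$ is étale with trivial residue extension. So $\nu$ restricts to a flag valuation of rank $c$ on $X$. Choose $x_i\in\mathbb C(X)$ congruent to $z_i$ modulo $(z)^2$ at that generic point.

The body $P=P_\nu(L)$ lies in $[0,\tau]^c$. Taking leading coefficients gives $h^0(X,kL)\le\#(kP\cap\mathbb Z^c)\,h^0(\tilde F,kL)$ for divisible $k$. Hence
$$L^t\le t!\operatorname{vol}(P)\,L_F^{t-c}.\tag{4.1}$$
A subvariety through a very general point belongs to a covering family whose general member has the same degree. This proves (a).

**Step 2: choice of the family.** Fix a large divisible $k$. There are a smooth affine open set $X^\circ\subset X$ with étale coordinates, and a nonzero $s\in H^0(kL)\otimes\mathcal O(X^\circ)$, such that $s$ vanishes to order at least $k\tau/2$ along the diagonal of $X\times X^\circ$.

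Put $b=\lfloor k\tau/4t\rfloor$. For $0\le i\le t$, let $Z_i$ be the common zero set of the derivatives of $s$ of order at most $ib$ in the second variable. Choose nested irreducible components of the $Z_i$ containing the diagonal. Their dimensions lie between $t$ and $2t-1$. So some $Z_i$ and $Z_{i+1}$ share such a component $W$.

Since $W$ dominates the first factor, derivatives in the second variable detect multiplicity along $W$. Thus the sections defining $Z_i$ have multiplicity at least $b$ along $W$.

Take the covering family formed by the components of the general fibres of $W\to X^\circ$. Each member is an irreducible component of the base locus of a subsystem of $|kL|$ that has multiplicity at least $b$ along it.

Intersect $c$ general divisors of that subsystem, discarding at each stage the components that do not contain the member. This gives $b^cL_F^{t-c}\le k^cL^t$. By (4.1),
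$$\operatorname{vol}P\ge(\tau/8t)^c/t!.\tag{4.2}$$

**Step 3: the shape of $P$.** Let $e_1,\dots,e_c$ be the standard basis, and put $e_0=0$ and $\mathbf1=\sum e_i$.

A section with leading exponent $u$ at a very general fibre moves in a family of sections with leading exponent $u$ at nearby fibres. If $u_i>0$, differentiating this family in the $i$-th base parameter gives a section with leading exponent $u-e_i$. So $P$ is closed under decreasing coordinates within $\mathbb R^c_{\ge0}$.

By (4.2) and $P\subset[0,\tau]^c$, every coordinate takes a value at least $\tau/\gamma$ on $P$. Hence $P$ contains the simplex with vertices $(\tau/\gamma)e_i$, $0\le i\le c$.

We can therefore choose a rational $0<\rho\le\gamma/\tau$ such that all the points $\mathbf1+e_i$ are interior to $\rho P$. In particular $\rho P+\mathbb Z^c=\mathbb R^c$.

Compose $\nu$ with a flag valuation $\nu_F$ of full rank on $F$, applied to leading coefficients. The resulting Okounkov body projects onto $P$. It contains $\{0\}\times P_{\nu_F}(L_F)$, because the restricted series of the ample divisor $L$ has full volume. Covering first $\mathbb R^c$ and then $\mathbb R^{t-c}$ by lattice translates gives $\mu(L)\le\rho+\mu(L_F)$.

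**Step 4: lifting sections.** We may assume $\Delta_Y$ has snc support. By the ramification formula its coefficients are at most $1-\varepsilon$. Its restriction to $\tilde F$ is thus the crepant pullback of an $\varepsilon$-lc pair $(F,\Delta_F)$ with $K_F+\Delta_F\sim_{\mathbb Q}\kappa L_F$.

Lemma 2.2 gives a log resolution $Y'\to X$, also resolving $\Delta$, $\Xi$ and the $x_j$, with effective divisors $D'_0,\dots,D_c'$ such that
$$\nu(D'_i)=\mathbf1+e_i,\qquad\rho L-D'_i\text{ is ample}.$$
The centre $G\subset E_1\cap\dots\cap E_c$ of $\nu$ is birational to $F$.

Add to $D'_i$ a general effective $\mathbb Q$-divisor in the class $\rho L-D'_i$. The result is the pullback of an effective $D_i\sim_{\mathbb Q}\rho L$ on $X$. The leading coefficient of $D_i$ defines an effective divisor $D_{i,F}\sim_{\mathbb Q}\rho L_F$. Put
$$\Xi_F=\Xi|_F+\sum_{i=0}^cD_{i,F},\qquad\lambda'=\lambda+(c+1)\rho.$$

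**Claim.** *Let $S$ be a Cartier divisor on $X$ with $S-(\kappa+\lambda')L$ nef. Let $s$ be a nonzero section of $S|_F$, with zero divisor $(s)$, such that $(F,\Delta_F+\Xi_F-(s))$ is klt. Then for each $0\le i\le c$ there is a section of $S$ on $X$ with value $e_i$ and leading coefficient $s$.*

To prove this, write
$$\Theta:=\Delta_{Y'}+\Xi+D'_i=\sum E_j+\operatorname{div}x^{e_i}+\Theta^\circ,$$
so that
$$\Theta^\circ=\Big(\Delta_{Y'}-\sum E_j+\operatorname{div}x^{\mathbf1}\Big)+\Xi+\big(D'_i-\operatorname{div}x^{\mathbf1+e_i}\big).$$
None of these three summands contains any $E_j$.

The first summand restricts on $G$ to the crepant transform of $\Delta_F$. To check this, take a form $\omega=dx_1\wedge\dots\wedge dx_c\wedge\theta$ with $\theta|_F\ne0$. Computed on $Y$, the divisor $\operatorname{div}_X\omega+\Delta$ restricts to $\operatorname{div}(\theta|_F)+\Delta_F$. Computed on $Y'$, it restricts to $\operatorname{div}(\theta|_G)$ plus the first summand, since $\omega/x^{\mathbf1}$ has residue $\pm\theta$ on $G$.

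The third summand restricts to at most $D_{i,F}$. Hence $\Theta^\circ|_G-(s)$ has coefficients less than 1, and $s$ is a section of $(S+\lceil-\Theta^\circ\rceil)|_G$.

The divisor $S-(K_{Y'}+\Theta)$ is ample, so Lemma 2.1 extends $s$ to a section $\tilde s$ on $Y'$. Then $x^{e_i}\tilde s$ is a section of $S+\sum E_j+\lceil-\Theta\rceil$.

The pushforward of $\sum E_j+\lceil-\Theta\rceil$ to $X$ is at most zero. Along $E_j$ its coefficient is $-\operatorname{ord}_{E_j}x^{e_i}\le0$, and elsewhere we use $\Delta+\Xi\ge0$. So $x^{e_i}\tilde s$ is a section of $S$ on $X$. This proves the Claim.

Suppose (c) fails. Then $(F,\Delta_F+\Xi_F)$ is klt. The Claim with $S=0$, $s=1$ and $i=1$ gives a nonconstant regular function on $X$, which is impossible. This proves (c).

**Step 5: admissibility.** Let $\Sigma_F$ be the sum of the prime divisors whose coefficient in $\Delta_F+\Xi_F$ is at least 1. Let $p$ be a general point of any other prime divisor of $F$. We may regard $p$ as a point of $\tilde F$.

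The klt condition on $s$ in the Claim is membership in an ideal sheaf that is trivial at $p$. So for sufficiently ample $S$, the allowed sections $s$ generate 1-jets at $p$.

Their lifts of value 0 give local coordinates along $\tilde F$. If $s(p)\ne0$, its lifts of values $e_1,\dots,e_c$ vanish on $\tilde F$, and their differentials at $p$ form an invertible triangular matrix in $dz_1,\dots,dz_c$. All these sections come from $X$. So $g$ is unramified at $p$, and it is étale there because $X$ is normal.

Thus $X$ is smooth at $g(p)$, and $\Delta_Y=g^*\Delta$ near $p$. Restricting the inequality $\Delta+\Xi\ge\Sigma$ to $F$ shows that $g(p)\notin\Sigma$. Hence near $p$ the divisor $\Delta_F$ vanishes and $L_F$ is integral. So $\Sigma_F$ and $\Xi_F$ satisfy Definition 2.4. ∎

## 5. Local indices

We use the following theorem of Xu–Zhuang [XZ, Corollary 1.4]. At a klt point $x$ of a $t$-fold, the local fundamental group of the smooth locus has order at most $t^t/\widehat{\operatorname{vol}}(x)$. Here $\widehat{\operatorname{vol}}(x)=\inf A(v)^t\operatorname{vol}(v)$, over valuations $v$ centred at $x$ with $A(v)<\infty$.

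**Lemma 5.1.** *Let $X$ and $L$ be as in Theorem B, with $\dim X=t$. Put $\alpha=\alpha(X,0;L)$ and $r=t^t/(\alpha^tL^t)$. Then the Cartier index of $L$ at each point is at most $r$, and*
$$\tau(L)\ge\frac1{2(t+1)^2r^4}.$$

*Proof.* Let $v$ be centred at $x$. If $s^t\operatorname{vol}(v)<L^t$, counting sections gives an effective $D\sim_{\mathbb Q}L$ with $v(D)\ge s$, and then $A(v)\ge\alpha s$. Hence $\widehat{\operatorname{vol}}(x)\ge\alpha^tL^t$, a known inequality (compare [BJ]). The local index-one cover of $L$ is étale over the smooth locus, so its degree is at most $r$.

By Kawamata–Viehweg vanishing, for $k\ge2$ the number $h^0(kL)$ equals the quasi-polynomial
$$\chi(k)=\chi(X,\mathcal O_X(kL))=\sum_\zeta p_\zeta(k)\zeta^k,\qquad\deg p_\zeta\le t,$$
where $\zeta$ runs over roots of unity.

Suppose $\zeta$ has order $o>r$. At each point, all large multiples of the local index give sections not vanishing there, and some of these multiples are not divisible by $o$. So $\bigoplus_k H^0(kL)$ is finite over a subalgebra generated by finitely many homogeneous elements of degrees not divisible by $o$. Its Hilbert series has no pole at $\zeta^{-1}$, and therefore $p_\zeta=0$.

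Put $q=(t+1)\lfloor r\rfloor^2$. The sequence $\chi(k)$, and each sequence $\chi(kk_0)-1$ with $k_0\geq1$ fixed, is nonzero and satisfies a linear recurrence of order at most $q$ with nonzero characteristic roots. So none of them vanishes at $q$ consecutive integers.

Choose $2\le k_0\le q+1$ with $h^0(k_0L)\ge1$. Then choose $1\le k\le q$ with $h^0(kk_0L)\ge2$. Some member of $|kk_0L|$ passes through a very general point, so $\tau(L)\ge1/(q(q+1))$. ∎

## 6. Proofs of the main theorems

### 6.1. A chain of subvarieties

Start from the $0$-admissible triple $(X,0,L)$, with $\Sigma=0$. In Theorem A take $L=-K_X$. Apply Proposition 4.1 repeatedly to obtain triples $(X_i,\Delta_i,L_i)$ of dimensions
$$n=t_0>t_1>\dots>t_l=0.$$
Denote their data by $\lambda_i,\Sigma_i,\alpha_i,\mu_i$ and, for $i<l$, by $\tau_i$. Choose each member very generally, so that for $j<i$ the variety $X_i$ maps birationally onto a subvariety through a very general point of $X_j$. Put
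$$h=\max\{1,1/\tau_0,\dots,1/\tau_{l-1}\},\qquad d_i=\max\{1,h^{t_i}L_i^{t_i}\},\qquad\ell=\log(2/\varepsilon).$$

Proposition 4.1 gives
$$\mu_i\le\gamma_{t_i}h,\qquad d_j\le t_j!\,(h\tau_j)^{t_j-t_i}d_i\quad(j<i).\tag{6.1}$$
It also gives $\lambda_i\le\sum_{j<i}\gamma_{t_j}/\tau_j$. Since $\sum_{j<i}2^{-t_j}<1$, for every $i>0$ there is an index $j(i)<i$ such that
$$\tau_j\le\gamma_{t_j}/\lambda_i\qquad\text{for }j=j(i).\tag{6.2}$$

Let $i<l$, and suppose that $\lambda_i\le h$ or $\Sigma_i=0$. In the second case the triple is $0$-admissible. In both cases Theorem 3.1 applies with an integer $m$ between $h$ and $\gamma_{t_i}h$, and gives
$$\alpha_i+1+\kappa\ge h/(\gamma_{t_i}d_i).\tag{6.3}$$
Consequently, for any $i<l$,
$$\alpha_i\le\lambda_i\quad\Longrightarrow\quad h\le\gamma_{t_i}d_i(\lambda_i+1+\kappa),\tag{6.4}$$
the conclusion being trivial when $\lambda_i>h$.

**Jumps.** Suppose $i>0$ and a number $x\ge d_i$ satisfies
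$$h/\lambda_i\le\gamma_{t_i}x.\tag{6.5}$$
A *jump* replaces $(i,x)$ by $(j,x')$, where $j=j(i)$ and $x'=\max\{x,d_j,h\tau_j\}$. By (6.1) and (6.2),
$$x'\le\gamma_{t_j}x^{1+t_j-t_i}.$$
Since $1+c\le2^c$ for integers $c\ge1$,
$$2^{-t_j}\log x'\le2^{-t_i}\log x+2^{-t_j}\log\gamma_{t_j}.$$
The function $t\mapsto\gamma_t$ here is the same for all jumps below, and $\sum_t2^{-t}\log\gamma_t=O(\ell)$. Therefore:

> $(*)$ Any sequence of jumps increases $2^{-t_i}\log x$ by at most $O(\ell)$ in total.

### 6.2. A bound for $h$

Suppose $h>1$. Start at an index $i$ with $h\tau_i=1$. There $d_i=1$, and we take $x=1$.

As long as $\Sigma_i\ne0$ and $\lambda_i\ge1$, we have $i>0$ and $\alpha_i\le\lambda_i$. So (6.4) gives (6.5), and we jump. The process stops at a pair $(i_*,x_*)$. Put $t=t_{i_*}\geq1$. By construction and by $(*)$,
$$x_*\ge\max\{d_{i_*},h\tau_{i_*}\},\qquad\log x_*=O(2^t\ell).$$

If $\Sigma_{i_*}\ne0$, then $\lambda_{i_*}<1$, and (6.4) gives $h\le\gamma_tx_*$.

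If $\Sigma_{i_*}=0$, then $\Delta_{i_*}=0$ and $L_{i_*}$ is integral. By (6.3), either $h\le\gamma_tx_*$ or $\alpha_{i_*}\ge h/(\gamma_tx_*)$.

Consider the latter case. Lemma 2.3 and (6.1) give $L_{i_*}^t\ge(\gamma_th)^{-t}$. So Lemma 5.1 applies with $r\le(\gamma_tx_*)^t$, and
$$h\le x_*/\tau_{i_*}\le\gamma_tx_*^{4t+1}.$$

In every case,
$$\log\max\{h,x_*\}=O(t2^t\ell).\tag{6.6}$$

### 6.3. Proof of Theorem B

By (6.1) and (6.6), there is an integer $m>\mu(L)$ with $\log m=O(n2^n\ell)$. By Lemma 2.3, we have $L^n\ge m^{-n}$, and $|K_X+3mL|$ is generically finite.

Let $H'$ be the free moving part of this system on a log resolution $Y$. Then $(3m+1)L-H'$ is $\mathbb Q$-linearly equivalent to an effective divisor. Every curve $\Gamma$ through a general point $p$ therefore satisfies
$$(3m+1)L\cdot\Gamma\ge H'\cdot\Gamma\ge\operatorname{mult}_p\Gamma.$$

Let $k>2n(3m+1)$, and blow up two general points of $Y$, with exceptional divisors $E_1,E_2$. Then $kL-nE_1-nE_2$ is nef and big. By Kawamata–Viehweg vanishing, $|K_Y+\lceil kL\rceil|$ separates the two points. Its sections push forward to sections of $K_X+kL$, so $|K_X+kL|$ is birational. ∎

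### 6.4. Proof of Theorem A

Now $\kappa=-1$. We claim that (6.5) holds for every $i>0$ and every $x\ge\max\{h,d_i\}$. This is clear if $\lambda_i\ge1$. If $\lambda_i<1$, it follows from Proposition 4.1(c) and (6.4). So from any such pair $(i,x)$ we can keep jumping until we reach the index $0$.

(1) If $h=1$, start from $(l,1)$. Otherwise start from $(i_*,\max\{h,x_*\})$. By (6.6) and $(*)$,
$$\log d_0=O(n2^n\ell).$$
We have $(-K_X)^n\le d_0$. By (6.3), $\alpha(X)\ge h/(\gamma_nd_0)$. Since $(-K_X)^n\ge(\gamma_nh)^{-n}$, Lemma 5.1 bounds the local indices by $(\gamma_nd_0)^n$.

(2) If $rK_X$ is Cartier, we may take $\varepsilon=1/r$. Each $rL_i$ is ample and Cartier, so $\tau_i\ge1/r$ and hence $h\le r$. Start from $(l,h)$, where $t_l=0$. Then $(*)$ gives $\log d_0=O(2^n\log(2r))$. ∎

## References

[AI] F. Ambro, A. Ito, *Successive minima of line bundles*, arXiv:1901.09341.

[B1] C. Birkar, *Singularities of linear systems and boundedness of Fano varieties*, Ann. of Math. 193 (2021).

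[B2] C. Birkar, *Geometry of polarised varieties*, Publ. Math. IHÉS 137 (2023).

[B3] C. Birkar, *Anticanonical volume of Fano 4-folds*, arXiv:2205.05288.

[BCHM] C. Birkar, P. Cascini, C. Hacon, J. McKernan, *Existence of minimal models for varieties of log general type*, J. Amer. Math. Soc. 23 (2010).

[BDY] P. Bie, P. Du, Z. Yu, *Sharp polynomial upper bounds for anticanonical volumes*, arXiv:2610.10537.

[BJ] H. Blum, M. Jonsson, *Thresholds, valuations, and K-stability*, Adv. Math. 365 (2020).

[BKN] G. Balletti, A. Kasprzyk, B. Nill, *On the maximum dual volume of a canonical Fano polytope*, Forum Math. Sigma 10 (2022).

[BY] P. Bie, Z. Yu, *Sharp anticanonical volume bounds for Gorenstein Fano fourfolds of Picard number one*, arXiv:2610.09419.

[CC] J. A. Chen, M. Chen, *Explicit birational geometry of 3-folds and 4-folds of general type, III*, Compos. Math. 151 (2015).

[EKL] L. Ein, O. Küchle, R. Lazarsfeld, *Local positivity of ample line bundles*, J. Differential Geom. 42 (1995).

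[ETW] L. Esser, B. Totaro, C. Wang, *Varieties of general type with doubly exponential asymptotics*, arXiv:2109.13383.

[FL] M. Fulger, V. Lozovanu, *Infinitesimal successive minima, partial jets and convex geometry*, arXiv:2503.11042.

[HM] C. Hacon, J. McKernan, *Boundedness of pluricanonical maps of varieties of general type*, Invent. Math. 166 (2006).

[HMX] C. Hacon, J. McKernan, C. Xu, *ACC for log canonical thresholds*, Ann. of Math. 180 (2014).

[JZZ] C. Jiang, T. Zhang, Y. Zou, *A canonical Fano threefold has degree ≤ 72*, arXiv:2510.06856.

[K] I. Karzhemanov, *On Fano threefolds with canonical Gorenstein singularities*, arXiv:0805.3927.

[LM] R. Lazarsfeld, M. Mustaţă, *Convex bodies associated to linear series*, Ann. Sci. Éc. Norm. Supér. 42 (2009).

[P] Yu. Prokhorov, *On the degree of Fano threefolds with canonical Gorenstein singularities*, Sb. Math. 196 (2005).

[Ta] S. Takayama, *Pluricanonical systems on algebraic varieties of general type*, Invent. Math. 165 (2006).

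[Ts] H. Tsuji, *Pluricanonical systems of projective varieties of general type II*, Osaka J. Math. 44 (2007).

[XZ] C. Xu, Z. Zhuang, *Uniqueness of the minimizer of the normalized volume function*, arXiv:2005.08303.
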